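# Approximate Bézout zeros in worst-case polynomial time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a deterministic algorithm that takes any $n$ homogeneous complex polynomials in $n+1$ variables and finds a projective point with residual at most $\varepsilon$. Its bit complexity is polynomial in the input size and $\log(1/\varepsilon)$. No genericity or conditioning is assumed. As a consequence, an approximate zero in the sense of Smale's 17th problem can be computed deterministically in time polynomial in the input size and the *logarithm* of the condition number. We also give a Las Vegas polynomial-time algorithm for multihomogeneous systems with positive Bézout number. It solves every problem in the search class MHS, including quantum SAT with a system of distinct representatives.

## 1. Introduction

### 1.1 The problem and previous results

By Bézout's theorem, $n$ homogeneous polynomials of positive degree have a common zero in $\mathbb P^n(\mathbb C)$. Smale's 17th problem [Sm] asks whether a zero can be approximated in polynomial time *on average*. We treat the worst case.

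Write $N$ for the number of coefficients of a dense system $f$, $d$ for its largest degree, and $\mu_{\max}(f)$ for the largest Shub–Smale condition number of its zeros. The best previous results known to us are as follows.

- **Average case.** Beltrán and Pardo [BP] gave a randomized average polynomial-time algorithm. Lairez made it deterministic by extracting randomness from the random input [L1], and later reached randomized average cost $N^{1+o(1)}$ [L2]. Bürgisser, Cucker and Lairez [BCL] treated systems of low evaluation cost, on average over unitarily invariant distributions.
- **Individual and smoothed inputs.** The randomized algorithm of Bürgisser and Cucker [BC] takes $O(d^3nN\mu_{\max}(f)^2)$ expected steps. Under Gaussian perturbations of size $\tau$, its cost is polynomial in $N$ and $1/\tau$. Beltrán and Shub [BS] proved that much shorter homotopy paths exist, but their result is not effective.
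- **Worst case.** General methods such as Renegar's [Re] take time exponential in $n$. The decision problem for arbitrary systems was recently placed in the counting hierarchy [AGS].
- **Multihomogeneous systems.** Aldi, Gharibian and Rudolph [AGR] defined the class MHS $\subseteq$ TFNP by the problem of approximately solving multihomogeneous systems with positive Bézout number. They proved that quantum SAT with a system of distinct representatives (SDR) is complete for it. Noting that even the homogeneous problem was open, they interpreted this as evidence of intractability. Parameterized algorithms were known for special cases [ABGS, AGR].

We know of no earlier algorithm, even a randomized one, whose cost on every system of quadrics is polynomial in the input size and $\log(1/\varepsilon)$.

### 1.2 New results

Unless stated otherwise, polynomials are given by division-free arithmetic circuits over $\mathbb Q(i)$. The *size* $S$ is the bit length of the circuit plus its formal degree, where variables and constants both have formal degree one. This covers dense polynomials, formulas and algebraic branching programs. Norms are Euclidean or operator norms, and $0<\varepsilon\le 1/2$ is a power of two.

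**Theorem 1.** *Given a polynomial map $f:\mathbb C^{n+1}\to\mathbb C^n$ with $f(0)=0$, a deterministic algorithm finds $x\in\mathbb Q(i)^{n+1}$ with*
$$1<\|x\|\le2,\qquad \|f(x)\|\le\varepsilon$$
*in $(S+\log(1/\varepsilon))^{O(1)}$ bit operations.*

**Corollary 2.** *Given $n$ homogeneous polynomials of positive degree in $n+1$ variables, one can find $x$ with $\|x\|_\infty=1$ and $\|f(x)\|\le\varepsilon$ in deterministic time polynomial in the input size and $\log(1/\varepsilon)$. This also holds for polynomials given as lists of monomials with exponents in binary.*

The next theorem is in Smale's setting. Inputs are dense, the machine is a real-number machine with square roots, and an *approximate zero* is a point from which projective Newton iteration converges quadratically at once.

**Theorem 3.** *A deterministic algorithm computes an approximate zero of every homogeneous system $f$ with $\mu_{\max}(f)<\infty$ in*
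$$(N+\log\mu_{\max}(f))^{O(1)}$$
*operations. If $f$ is Gaussian with mean $\bar f$ and covariance $\tau^2I$ in the Bombieri–Weyl norm, where $\|\bar f\|\le1$ and $0<\tau\le1$, the expected cost is $(N+\log(1/\tau))^{O(1)}$.*

Compared with [BC], this improves the dependence on $\mu_{\max}$ and on $1/\tau$ exponentially, and it removes the randomization.

Finally, let $X=\prod_j\mathbb P^{n_j}$, with $n_j\ge1$ and $\sum_jn_j=n$. For multidegrees $\mathbf d_i=(d_{ij})_j$, the Bézout number $\operatorname{Bez}(\mathbf d_1,\dots,\mathbf d_n)$ is the coefficient of $\prod_jh_j^{n_j}$ in $\prod_i\sum_jd_{ij}h_j$.

**Theorem 4.** *Let $f_1,\dots,f_n$ be densely encoded multihomogeneous polynomials on $X$ over $\mathbb Q(i)$, with positive Bézout number. A Las Vegas algorithm finds $x=(x^{(j)})_j$ with all $\|x^{(j)}\|_\infty=1$ and all $|f_i(x)|\le\varepsilon$. Its expected bit complexity is polynomial in the input size and $\log(1/\varepsilon)$.*

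The systems defining MHS have bounded degree and block size, so their dense encodings have polynomial size. Hence **every problem in MHS is solvable in zero-error expected polynomial time**. This includes finding a product-state solution of quantum SAT with an SDR to inverse exponential error.

Theorems 1 and 4 bound the residual. They do not bound the distance to an exact zero of an arbitrarily ill-conditioned system. We have not optimized exponents, and on dense random inputs the algorithm of [L2] is faster.

### 1.3 The idea and related work

Our method resembles that of Weigl and Schiela [WS], who, following Deuflhard, globalize Newton's method for maps into vector bundles by following a *Newton path*. The residual is transported to one fibre and scaled down there. A new path starts at every iterate, and steps are controlled by affine covariant quantities in the domain.

A homogeneous system of common degree $d$ is a section of $\mathcal O(d)^{\oplus n}$. Under scalar transport, its Newton path lifts to a level curve $f(x)=f(x_0)$ in $\mathbb C^{n+1}$. On that curve, reducing the projective residual means increasing $\|x\|$.

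Our algorithm moves on a whole *complex* level curve. We construct a subharmonic potential from an affine covariant step size, and show that a greedy step always increases it. For Theorem 4 we follow homotopy paths one line bundle at a time, and bound their average cost by the Riemann–Hurwitz formula.

Several ingredients come from earlier work. The vector field below is Branin's [Br], and the step size is modelled on Smale's $\gamma$. Moving towards large derivatives is the idea behind Zalcman's rescaling lemma [Za]. Section 5 uses linear-product start systems [MS], equation-by-equation homotopies [HSW], uniformly random starting zeros [BP], and series predictors as in [TVV, GL].

## 2. A standard lemma

**Lemma 5.** *Let $G$ be a holomorphic map from the unit ball about $a\in\mathbb C^k$ to $\mathbb C^k$. Suppose $\|D^2G\|\le A$ and $\|DG(a)^{-1}\|\le A$, where $A\ge1$. On the closed ball of radius $1/(2A^2)$ about $a$,*
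$$\|DG(z)^{-1}\|\le2A,\qquad \|z-z'\|\le2A\|G(z)-G(z')\|.$$
*The image of this ball contains the ball of radius $1/(4A^3)$ about $G(a)$.*

*Proof.* On this ball $\|I-DG(a)^{-1}DG(z)\|\le1/2$, which gives both inequalities. If $\|b-G(a)\|\le1/(4A^3)$, then $z\mapsto z-DG(a)^{-1}(G(z)-b)$ is a contraction of the ball. ∎

## 3. Proof of Theorem 1

### 3.1 Normalization

For $F:\mathbb C^{n+1}\to\mathbb C^n$, define the vector field $v$ by
$$\ell(v(x))=\det\begin{pmatrix}DF(x)\\ \ell\end{pmatrix}\quad\text{for all linear forms }\ell .$$
Then $DF\cdot v=0$, so the flow of $v$ preserves $F$. Where $v\ne0$, it spans $\ker DF$.

Let $J$ consist of the first $n$ columns of $Df(0)$. Among the $n+1$ numbers $\alpha=l\varepsilon/(4(n+1))$, $1\le l\le n+1$, one is at distance at least $\varepsilon/(8(n+1))$ from every eigenvalue of $-J$. By trying all of them we find $\alpha\le\varepsilon/4$ with
$$|\det(J+\alpha I)|\ge\big(\varepsilon/(8(n+1))\big)^n .$$

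Compute an integer $B\le2^{S^{O(1)}}$ such that
$$F(x)=\big(f(x)+\alpha(x_1,\dots,x_n)\big)/B$$
and its first two derivatives have norm at most $1/n$ for $\|x\|\le4$. Such a bound is obtained by replacing the constants of the circuit by upper bounds for their moduli. Put
$$L=n+10+\lceil n\log(8(n+1)B/\varepsilon)\rceil .$$
By Hadamard's inequality,
$$\|F\|,\ \|DF\|,\ \|D^2F\|,\ \|v\|,\ \|Dv\|\le1\ \text{ for }\|x\|\le4,\qquad \|v(0)\|\ge e^{-L}. \tag{1}$$

It suffices to find $x$ with $1<\|x\|\le2$ and $\|F(x)\|\le e^{-L}$, because then $\|f(x)\|\le Be^{-L}+2\alpha\le\varepsilon$.

### 3.2 The potential

Let $\phi_t$ be the complex-time flow of $v$. Define polynomial maps $v_0=v$ and $v_j=\frac1jDv_{j-1}\cdot v$, so that
$$v(\phi_t(x))=\sum_{j\ge0}v_j(x)t^j .$$
For $\|x\|\le3$, (1) shows that the flow exists for $|t|<1$. Gronwall's inequality gives $\|v(\phi_t(x))\|\le e\|v(x)\|$ there. By Cauchy's estimate,
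$$\|v_j(x)\|\le e\|v(x)\|\qquad(\|x\|\le3). \tag{2}$$

Set $m=400L$ and $\eta=1/(1000m)$, and note that $\eta\ge e^{-2L}$. Where $v(x)\ne0$, define
$$\gamma_0(x)=\frac{\|v(x)\|}{\eta},\qquad \gamma_j(x)=\left(\frac{\|v_j(x)\|}{\eta\|v(x)\|}\right)^{1/j}\ (j\ge1),\qquad \gamma(x)=\max_{0\le j\le m}\gamma_j(x).$$
The potential is
$$U(x)=\log\gamma(x)+\chi(\log\|v(x)\|)+\|x\|^2,\qquad \chi(u)=2u+Le^{u/L}.$$
On $[-3L,0]$ we have $2\le\chi'\le3$ and $e^{-3}/L\le\chi''\le1$.

By (1), $U(0)\ge\log(1/\eta)-3L$. By (2), $\gamma\le e/\eta$. Hence, for $\|x\|\le1$,
$$U(x)-U(0)\le4L+2+2\log\|v(x)\|\le 4L+2. \tag{3}$$
Call $x$ *admissible* if $\|x\|\le1$ and $\|v(x)\|\ge e^{-2L-1}$. By (3), every point of the unit ball with $U(x)\ge U(0)$ is admissible.

### 3.3 Finitely many coefficients control the flow

The number $\gamma(x)$ involves only finitely many Taylor coefficients. It nevertheless controls the true flow, because the flow has $n$ first integrals.

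**Lemma 6.** *Let $x$ be admissible, $s=\|v(x)\|$ and $\gamma=\gamma(x)$. Then $y(t)=\phi_{t/\gamma}(x)$ is holomorphic on $|t|\le0.85$, and on that disc*
$$\|y(t)-x\|\le2\eta,\qquad \|v(y(t))-v(x)\|\le20\eta s .$$

*Proof.* Consider the Taylor polynomial
$$p(t)=x+\sum_{j=0}^m\frac{v_j(x)}{j+1}\,(t/\gamma)^{j+1}.$$
We have $s/\gamma\le\eta$, and $\|v_j(x)\|\le\eta s\gamma^j$ for $1\le j\le m$. So for $|t|\le0.95$,
$$\|\gamma p'(t)-v(x)\|\le19\eta s,\qquad \|p(t)-x\|\le1.1\eta .$$

The functions $F(p(t))-F(x)$ and $v(p(t))-\gamma p'(t)$ vanish to order at least $m+1$ at $0$. Both are bounded by $3$ on this disc. By the Schwarz lemma, on $|t|\le0.9$ both have norm at most
$$3(18/19)^{m+1}\le e^{-20L}.$$

Let $\ell(w)=\langle w,v(x)\rangle/s$ and $G=(F,\ell)$. For $|t|\le0.9$,
$$|\det DG(p(t))|=|\ell(v(p(t)))|\ge s/2 .$$
Since $\|DG\|\le\sqrt2$ and $s\ge e^{-3L}$, we get $\|DG(p(t))^{-1}\|\le2^{n/2+1}/s\le e^{4L}$. Lemma 5 gives a locally unique point $q(t)$ with
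$$F(q(t))=F(x),\qquad \ell(q(t))=\ell(p(t)),\qquad \|q(t)-p(t)\|\le2e^{-16L}.$$
By the implicit function theorem $q$ is holomorphic, and $q(0)=x$. Moreover $\|v(q)-\gamma p'\|\le e^{-15L}\le\eta s$. Therefore
$$\|q-x\|\le2\eta,\qquad \|v(q)-v(x)\|\le20\eta s .$$

It remains to reparametrize $q$. Since $F(q)$ is constant, $\gamma q'=\lambda v(q)$ for a scalar function $\lambda$. Applying $\ell$ gives $\lambda=\ell(\gamma p')/\ell(v(q))$, so $|\lambda-1|\le2e^{-12L}\le0.01$.

Put $\theta(t)=\int_0^t\lambda$. For $|w|\le0.86$, the map $t\mapsto w+t-\theta(t)$ is a contraction of the disc $|t|\le0.9$. So $\theta$ has a holomorphic right inverse there. The function $y=q\circ\theta^{-1}$ satisfies $\gamma y'=v(y)$ and $y(0)=x$, and it inherits the bounds on $q$. ∎

### 3.4 Some step increases the potential

Put $r=1/200$, $\Delta=r^2\eta^2/(800L)$ and $\nu=\lceil4/\Delta\rceil$. Then $\Delta=\Theta(L^{-3})$ and $\nu\ge100m$. Define the test set
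$$T=\{\tfrac34\omega:\omega^\nu=1\}\cup\{r\omega:\omega^\nu=1\}.$$

**Lemma 7.** *In the setting of Lemma 6, some $t\in T$ satisfies $U(y(t))\ge U(x)+\Delta$.*

*Proof.* Let $g(t)=v(y(t))/s$ and $b(t)=\log\|g(t)\|$. By Lemma 6, $\|g-g(0)\|\le20\eta$ and $|b|\le21\eta$ on $|t|\le0.85$. The flow property gives, for $j\ge1$,
$$\gamma_j(y(t))=\gamma\cdot\left(\frac{\|g^{(j)}(t)\|}{j!\,\eta\,\|g(t)\|}\right)^{1/j}. \tag{4}$$
Choose $j\le m$ with $\gamma_j(x)=\gamma$.

**Case $j\ge2$.** Let $k(t)=g^{(j-1)}(t)/(j-1)!=\sum_lk_lt^l$. By (4), $\|k_1\|=j\eta\ge2\eta$.

Cauchy's estimate with radius $0.05$ gives $\|k\|\le20^m\eta$ on $|t|\le0.8$. Hence $\|k_l\|\le20^m\eta\,(0.8)^{-l}$. Now
$$\frac1\nu\sum_{\omega^\nu=1}\omega^{-1}k(\tfrac34\omega)=\tfrac34k_1+\sum_{l\ge1}k_{1+l\nu}(\tfrac34)^{1+l\nu}.$$
The last sum has norm at most $20^m\eta\sum_{l\ge1}(15/16)^{100ml}\le0.01\eta$. So some $t=\frac34\omega$ has $\|k(t)\|\ge1.49\eta$. By (4),
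$$\gamma(y(t))\ge\gamma_{j-1}(y(t))\ge1.4^{1/m}\gamma .$$

Thus the first term of $U$ increases by at least $1/(3m)$. The second decreases by at most $63\eta$, and the third by at most $4\eta$. The net gain is at least $1/(4m)\ge\Delta$.

**Case $j\in\{0,1\}$.** On $|t|\le r$, Cauchy's estimate gives $\|g'\|\le25\eta$ and $\|g''\|\le63\eta$. Also $y'=(s/\gamma)g$. Consequently:

- if $j=0$, then $s/\gamma=\eta$, so $\|y'\|\ge\eta/2$ on this disc;
- if $j=1$, then $\|g'(0)\|=\eta$, so $\|g'\|\ge\eta/2$ on this disc.

Define
$$W(t)=\log\gamma_j(y(t))+\chi(\log s+b(t))+\|y(t)\|^2 .$$
Then $W(t)\le U(y(t))$ and $W(0)=U(x)$. Up to an additive constant, the first term is $b$ if $j=0$, and $\log\|g'\|-b$ if $j=1$. The bounds above show that $W$ is smooth and $200$-Lipschitz on $|t|\le r$.

The logarithm of the norm of a holomorphic vector function is subharmonic. Differentiating $e^{2b}=\|g\|^2$ gives
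$$2b_{t\bar t}+4|b_t|^2=\|g'\|^2/\|g\|^2 .$$
Since $\log s+b\in[-3L,0]$, we have $\chi'-1\ge\chi''/2$. In both subcases, therefore,
$$W_{t\bar t}\ \ge\ (\chi'-1)b_{t\bar t}+\chi''|b_t|^2+\|y'\|^2\ \ge\ \frac{\chi''}{4}\frac{\|g'\|^2}{\|g\|^2}+\|y'\|^2\ \ge\ \frac{\eta^2}{400L}.$$

So the mean of $W$ on $|t|=r$ is at least $W(0)+2\Delta$. Every point of that circle is within $\pi r/\nu$ of a point of $T$. Passing to that point changes $W$ by at most $\pi/\nu\le\Delta$. ∎

### 3.5 The algorithm

Let $P=CL^2$ for a sufficiently large absolute constant $C$. Start at $x=0$. While $\|x\|\le1$, do the following.

1. For each $t\in T$, compute a dyadic point $\hat y(t)$ within $2^{-P}$ of $y(t)=\phi_{t/\gamma(x)}(x)$, with $O(P)$ bits per coordinate.
2. Evaluate each $U(\hat y(t))$ to within $\Delta/8$.
3. Replace $x$ by the point with the largest computed value.

**Rounding.** Let $x$ be admissible and $y=y(t)$. Then $\|v(y)\|\ge e^{-3L}$ and $\gamma(y)\ge e^{-3L}$. If $\gamma(y)=\gamma_j(y)$ with $1\le j\le m$, then
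$$\|v_j(y)\|=\eta\|v(y)\|\gamma(y)^j\ge e^{-5L-3Lm}.$$
By (2) and Cauchy's estimate, every $v_j$ is $e$-Lipschitz on the ball of radius $2$. For large $C$ it follows that $v(\hat y)\ne0$ and $U(\hat y)\ge U(y)-\Delta/4$.

**Correctness.** By Lemma 7, each iteration from an admissible point increases $U$ by at least $\Delta/2$. By (3) and induction, all iterates in the unit ball are admissible, and the loop ends after $O(L/\Delta)=O(L^4)$ iterations.

Each iteration moves $x$ by at most $3\eta$. It changes $F(x)$ by at most $2^{-P}$, because the exact flow preserves $F$. Since $F(0)=0$, the final point satisfies $1<\|x\|\le2$ and $\|F(x)\|\le O(L^4)2^{-P}\le e^{-L}$.

**Bit complexity.** Automatic differentiation and division-free determinant circuits give a circuit for $v$ of polynomial size and formal degree. The Taylor coefficients $a_j$ of $\phi_t(x)$ are computed exactly from $a_0=x$ and
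$$(j+1)a_{j+1}=v_j(x)=[t^j]\,v\Big(\sum_{l\le j}a_lt^l\Big).$$
The map $j!\,v_j$ arises from $v$ by $j$ differentiations along $v$. Its degree, and the bit lengths of its coefficients over a common denominator, are therefore polynomial in $j$, $S$ and $L$. So all numbers in the recursion have polynomial length.

By Lemma 6, the $j$th term of the series for $y(t)$ has norm at most $2\eta(15/17)^j$ for $j\ge1$ and $t\in T$. Thus $O(P)$ terms suffice. Roots, logarithms and exponentials are needed only to polynomially many bits. This proves Theorem 1. ∎

## 4. Homogeneous systems

### 4.1 Proof of Corollary 2

For circuit inputs, apply Theorem 1 to $z\mapsto f((n+1)z)$. This gives $x$ with $\|x\|_\infty\ge1$ and $\|f(x)\|\le\varepsilon$. Divide $x$ by a coordinate of largest modulus. By homogeneity, the residual does not increase.

Now suppose the exponents are binary and less than $2^{k+1}$. Introduce $K=(n+1)(k+1)$ variables $x_{a,l}$, for $0\le a\le n$ and $0\le l\le k$, with equations
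$$x_{a,l+1}-x_{a,l}^2=0\qquad(l<k).$$
Rewrite each $f_i$ as a multilinear polynomial in these variables, using the binary expansions of its exponents. There are $K-1$ equations in all, and they vanish at the origin.

Apply Theorem 1 with accuracy $\varepsilon'$, after scaling the variables by $2K$. We obtain a point whose coordinates have modulus at most $4K$, and one of them has modulus at least $2$. By induction,
$$|x_{a,l}-x_{a,0}^{2^l}|\le(8K+2)^l\varepsilon',$$
provided $(8K+2)^k\varepsilon'\le1$. Hence $x=(x_{a,0})_a$ has $\|x\|_\infty\ge1$ and $\|f(x)\|\le2^{S^{O(1)}}\varepsilon'$, where $S$ is the length of the binary input. Choose $\varepsilon'$ accordingly and normalize as before. ∎

### 4.2 Proof of Theorem 3

Linear systems are handled by linear algebra, so assume $d\ge2$. Use the Bombieri–Weyl norm and normalize $\|f\|=1$. On the unit ball, every system $g$ of the given degrees satisfies
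$$\|g(x)\|\le\|g\|,\qquad\|Dg(x)\|\le d\|g\|,\qquad\|D^2g(x)\|\le d^2\|g\|.$$

For a unit vector $x$, let $\sigma(g,x)$ be the $n$th singular value of $Dg(x)$. At a simple zero $\zeta$, the condition number is $\mu(f,\zeta)=\|Df(\zeta)^\dagger\operatorname{diag}(\sqrt{d_i})\|\ge1$. It lies between $1/\sigma(f,\zeta)$ and $\sqrt d/\sigma(f,\zeta)$.

We use the Shub–Smale criterion [BC, Theorem 2.2]: if $f(\zeta)=0$ and
$$d^{3/2}\mu(f,\zeta)\,d_{\mathbb P}(x,\zeta)\le3-\sqrt7,$$
then $x$ is an approximate zero of $f$.

**Claim.** *Suppose $\|g\|,\|h\|\le2$, $g(x)=0$, $\sigma(g,x)\ge s$ with $0<s\le1$, and $\delta=\|g-h\|\le s^2/(12d^2)$. Then $x$ continues along the segment from $g$ to $h$ with $\sigma\ge s/2$ throughout, and it moves a distance at most $2\delta/s$.*

Indeed, the continuation solves $\dot x=-Dg_t(x)^\dagger(h-g)(x)$, which preserves $\|x\|$. While $\sigma\ge s/2$, its speed is at most $2\delta/s$. So $\sigma$ changes by at most $d\delta+4d^2\delta/s<s/2$. This proves the claim.

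**Algorithm.** For $\varepsilon=1/2,1/4,\dots$, round $f$ to within $\varepsilon/2$ and use Theorem 1 to obtain a unit vector $x$ with $\|f(x)\|\le\varepsilon$. Stop when
$$\min(1,\sigma(f,x))\ge20d\sqrt\varepsilon .$$
This test is a positive semidefiniteness check. In each round, $x$ is an exact zero of the system $g_i=f_i-f_i(x)\langle\cdot,x\rangle^{d_i}$, and $\|g-f\|\le\varepsilon$.

**Correctness.** If the test succeeds, apply the claim from $g$ to $f$ with $s=10d\sqrt\varepsilon$. It gives a zero $\zeta$ of $f$ with $d_{\mathbb P}(x,\zeta)\le2\varepsilon/s$ and $\mu(f,\zeta)\le2\sqrt d/s$. The left side of the Shub–Smale criterion is at most $0.04$.

**Cost.** Put $s=1/\mu_{\max}(f)$ and suppose $\varepsilon\le(s/(100d))^2$. The system $f$ has $\prod_id_i$ simple zeros. By the claim, they continue to that many distinct simple zeros of $g$, each with $\sigma\ge s/2$.

By Bézout's inequality, the zero set of $g$ has at most $\prod_id_i$ irreducible components. So $x$ is one of these zeros. Then $\sigma(f,x)\ge s/2-d\varepsilon$, and the test succeeds. There are therefore $O(\log(d\mu_{\max}))$ rounds, which proves the first bound.

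For the Gaussian input before normalization, [BC, Theorem 3.6] states that
$$\mathbb E\big[\mu_2(f)^2/\|f\|^2\big]\le e(n+1)/(2\tau^2),$$
where $\mu_2^2$ is the average of $\mu^2$ over the zeros. We have $\mu_{\max}\le d^{n/2}\mu_2$ and $\mathbb E\|f\|^2\le1+2N$. By Cauchy–Schwarz, $\mathbb E\mu_{\max}=O(d^{n/2}N/\tau)$.

By Markov's inequality, $\log\mu_{\max}$ exceeds $\log\mathbb E\mu_{\max}+u$ with probability at most $e^{-u}$. So each fixed moment of $\log\mu_{\max}$ is polynomial in $N$ and $\log(1/\tau)$. This proves the second bound. ∎

## 5. Proof of Theorem 4

Let $S$ be the input size. In this section "poly" denotes a suitable fixed polynomial in $S$ and $\log(1/\varepsilon)$. Let $\mathcal D=\operatorname{Bez}(\mathbf d_1,\dots,\mathbf d_n)>0$.

Up to the factor $\prod_jn_j!$, a Bézout number is the permanent of the matrix $(d_{ij})$ with column $j$ repeated $n_j$ times. Besides the theorems of Bertini and Riemann–Hurwitz and the adjunction formula, we use three results.

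- **Jerrum–Sinclair–Vigoda [JSV].** Permanents of nonnegative matrices have a fully polynomial randomized approximation scheme. Weighted perfect matchings can be sampled in polynomial time to within any fixed total variation error.
- **Aleksandrov's inequality** (see [vL]). Fix all but two rows of a permanent to be nonnegative vectors, and let $Q$ be the resulting bilinear form. Then $Q(a,b)^2\ge Q(a,a)Q(b,b)$ for real $a$ and nonnegative $b$.
- **Schottky's theorem.** There is an absolute constant $R_0\ge4$ with the following property. If a holomorphic function on a disc omits $0$ and $1$ and has modulus at most $3$ at the centre, then it is bounded by $R_0$ on the concentric disc of half the radius.

Put $R=10R_0$. A *chart* of $X$ sets one coordinate in each block equal to $1$.

### 5.1 Ordering the equations

Let $\mathcal D_{ik}$ be the Bézout number with its $k$th argument replaced by $\mathbf d_i$. In particular $\mathcal D_{kk}=\mathcal D$.

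**Lemma 8.** *In polynomial time, with probability at least $0.99$, the equations can be ordered so that $\mathcal D_{ik}\le8\mathcal D$ whenever $i\le k$.*

*Proof.* We first derive the standard Fenchel-type inequality
$$Q(a,c)Q(b,b)\le2Q(a,b)Q(b,c)\qquad(a,b,c\ge0). \tag{5}$$
We may assume $Q(b,b)>0$. Write $a=\alpha b+a'$ and $c=\beta b+c'$, with $a'$ and $c'$ orthogonal to $b$ for $Q$. By Aleksandrov's inequality, $-Q$ is positive semidefinite on $b^\perp$. Since $Q(a,a)$ and $Q(c,c)$ are nonnegative, Cauchy–Schwarz gives $|Q(a',c')|\le\alpha\beta Q(b,b)$. This proves (5).

Apply (5) in rows $j\neq k$ with $(a,b,c)=(\mathbf d_i,\mathbf d_j,\mathbf d_k)$. It gives
$$\mathcal D_{ij}\mathcal D_{jk}\le2\mathcal D_{ik}\mathcal D .$$
So the relation "$k\prec i$ if $\mathcal D_{ik}>2\mathcal D$" is transitive and irreflexive.

Estimate all ratios $\mathcal D_{ik}/\mathcal D$ within a factor of $2$. Draw an arc $k\to i$ when the estimate exceeds $4$. Every arc satisfies $k\prec i$, so the graph is acyclic. Any topological order has the required property. ∎

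Assume this order from now on.

### 5.2 The homotopy

Let $g_i$ be a product of random linear forms, $d_{ij}$ of them in block $j$. Let $\tilde f_i=f_i+\kappa u_i$, where $\kappa=\varepsilon/(4S)$ and $u_i$ is a random dense polynomial of multidegree $\mathbf d_i$. All random coefficients are independent and uniform in $[-1,1]+i[-1,1]$. Their binary digits are drawn only as needed.

A *label* at level $k$ is a choice $\Lambda=(\ell_{k+1},\dots,\ell_n)$ of one linear factor from each of $g_{k+1},\dots,g_n$. Define
$$E^{k,\Lambda}=(\tilde f_1,\dots,\tilde f_k,\ell_{k+1},\dots,\ell_n)\qquad(0\le k\le n),$$
$$H^{k,\Lambda}_t=(\tilde f_1,\dots,\tilde f_{k-1},\,(1-t)g_k+t\tilde f_k,\,\ell_{k+1},\dots,\ell_n)\qquad(1\le k\le n).$$
Along a zero path, $\tilde f_k/g_k=-(1-t)/t$. So this is a Newton path for the transport defined by the local frame $g_k$.

By Bertini's theorem, almost surely the zeros of each $E^{k,\Lambda}$ are simple and their number is its Bézout number. Discard the labels for which that number is zero. By multilinearity, each level has exactly $\mathcal D$ labelled zeros. Almost surely, the labelled zeros of $H^k_0$ are exactly the labelled zeros at level $k-1$.

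**Lemma 9.** *There is $A=2^{\mathrm{poly}}$ such that the following holds with probability at least $0.9$. Every zero of every $H_0^{k,\Lambda}$ continues over $[0,1]$. Along each resulting path, $\|D_zH_t^{-1}\|\le A$ in every chart in which $\|z\|_\infty\le R+1$.*

*Proof.* At a zero, passing between two charts with bounded coordinates changes this norm by a factor of at most $2^{\mathrm{poly}}$. So it suffices to bound $|\det D_zH_t|$ from below at zeros in the unit polydiscs of the charts.

Fix $t_0\in(0,1]$ and put $\beta=\kappa t_0$. Fix also $k$, $\Lambda$, a chart, $t\in[t_0,1]$ and a point $z$. Since the Bézout number is positive, the equations can be matched to distinct chart variables, each in a block that the equation involves.

Let $c_i$ be the coefficient in equation $i$ of its matched variable. Condition on $g_k$ and on all coefficients except the $c_i$ and the constant terms. These $2n$ remaining coefficients are independent, with densities at most $\beta^{-2}$.

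The Jacobian determinant does not involve the constant terms. It has degree at most one in each $c_i$, and the coefficient of $c_1\cdots c_n$ is $\pm1$. For every $a\in\mathbb C$,
$$\mathbb E|c_i-a|^{-3/2}\le1+4\pi\beta^{-2}\le14\beta^{-2}.$$
Integrating one variable at a time gives $\mathbb E|\det D_zH_t|^{-3/2}\le(14\beta^{-2})^n$. Using the constant terms as well,
$$\Pr\big[\|H_t(z)\|_\infty\le\delta,\ |\det D_zH_t(z)|\le2\delta\big]\le(14\pi\beta^{-4})^n\,\delta^{2n}(2\delta)^{3/2}.$$

Both $H$ and its Jacobian determinant are $2^{\mathrm{poly}}$-Lipschitz in $(t,z)$. Take a net of $2^{\mathrm{poly}}\delta^{-2n-1}$ points, and a union bound over $k$, labels and charts. The probability that some zero with $t\ge t_0$ has $|\det|\le\delta$ is at most
$$2^{\mathrm{poly}}\beta^{-4n}\delta^{1/2}. \tag{6}$$
The same argument applies to the linear systems $E^{0,\Lambda}$.

First use (6) with $t_0=1$. With probability at least $0.99$, all zeros of all $E^{k,\Lambda}$ have $|\det|\ge2^{-\mathrm{poly}}$.

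A zero at level $k-1$ is independent of the factors of $g_k$ that are not in its label. There are $2^{\mathrm{poly}}$ such zeros. So with probability at least $0.99$, all those factors have modulus at least $2^{-\mathrm{poly}}$ at them. Then all zeros of $H_0^{k,\Lambda}$ have $|\det|\ge2^{-\mathrm{poly}}$.

By Lemma 5, these zeros continue with a bound of the same form up to some $t_0=2^{-\mathrm{poly}}$. Now use (6) with this $t_0$ and a small enough $\delta=2^{-\mathrm{poly}}$. Since $X$ is compact, the paths continue to $t=1$. ∎

Assume the event of Lemma 9. The $\mathcal D$ labelled paths of each stage are disjoint, so each stage is a bijection between consecutive levels.

Enlarge $A$ so that $A\ge100n$ and $A$ bounds the first and second derivatives of $H$ for $|t|\le2$, $\|z\|_\infty\le R+2$. Put $\rho_0=A^{-6}$. By Lemma 5, each path extends holomorphically to the disc of radius $\rho_0$ about any $t\in[0,1]$, and it moves by at most $1$ there.

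### 5.3 Few singularities per path

Fix $k$. For each label, let $C_\Lambda\subset X$ be defined by all equations of $H^{k,\Lambda}$ except the $k$th. Almost surely it is a smooth complete intersection curve on which $g_k$ and $\tilde f_k$ have no common zero.

Let $C$ be the disjoint union, over labels, of the components on which $\mathcal O(\mathbf d_k)$ has positive degree. Then
$$\pi=\frac{g_k}{g_k-\tilde f_k}:C\to\mathbb P^1$$
is a branched cover of degree $\mathcal D$. The paths of stage $k$ are the lifts of $[0,1]$.

Call $p\in C$ *special* if it is a ramification point of $\pi$, or an isolated zero of one of the forms $x^{(j)}_a$ or $x_a^{(j)}-x_b^{(j)}$. Let $e_p$ be the ramification index at $p$.

**Lemma 10.** $\sum_{p\text{ special}}e_p\le40n^2\mathcal D$.

*Proof.* By multilinearity and Lemma 8,
$$\deg_C\mathcal O(\mathbf d_i)\le\mathcal D_{ik}\le8\mathcal D\qquad(i\le k).$$
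A retained label has at most $n_j$ forms in block $j$, and $K_X$ has multidegree $(-n_j-1)_j$. Adjunction therefore gives $\deg K_C\le\sum_{i<k}\deg_C\mathcal O(\mathbf d_i)$. By Riemann–Hurwitz,
$$\sum_p(e_p-1)=\deg K_C+2\mathcal D\le8n\mathcal D .$$
So the ramification points contribute at most $16n\mathcal D$.

If block $j$ occurs in one of $\mathbf d_1,\dots,\mathbf d_k$, then a linear form in that block has at most $8\mathcal D$ isolated zeros on $C$.

Otherwise, $C_\Lambda$ is the product of a linear subspace of $\mathbb P^{n_j}$ with a subvariety of the other factors. That subspace is a point, because $\mathcal O(\mathbf d_k)$ has positive degree on $C_\Lambda$. Forms in such a block have no isolated zeros.

Up to sign there are at most $3n^2$ forms. So the unramified special points contribute at most $24n^2\mathcal D$. ∎

For a path $y(t)$, consider discs about $t$ of radius at most $1$ over which $\pi$ has a holomorphic section through $y(t)$ that avoids all special points. Let $\rho(t)$ be the supremum of their radii, and set $\rho(t)=0$ if $y(t)$ is special. Put $\bar\rho=\max(\rho,\rho_0)$. Both functions are $1$-Lipschitz.

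**Lemma 11.** *The average of $\int_0^1dt/\bar\rho(t)$ over the $\mathcal D$ paths of a stage is $O(n^2\log A)$.*

*Proof.* Suppose $\rho(t)<1$. Then the section reaches a special point $p$ over the boundary of its disc, since otherwise it would extend to a larger disc. So $\rho(t)=|t-\pi(p)|$. Moreover, $y(t)$ is the endpoint of a lift of the segment from $\pi(p)$ to $t$ that starts at $p$ and meets no other ramification point.

For given $p$ and $t$ there are at most $e_p$ such lifts. Hence
$$\sum_{\text{paths}}\frac1{\bar\rho(t)}\le\mathcal D+\sum_{p\text{ special}}\frac{e_p}{\max(|t-\pi(p)|,\rho_0)} .$$
The term for $p$ has integral $O(e_p\log(1/\rho_0))$ over $[0,1]$. Apply Lemma 10. ∎

### 5.4 Tracking a path

**Lemma 12.** *A path can be followed in at most $1+9\int_0^1dt/\bar\rho(t)$ steps, each of polynomial bit cost.*

*Proof.* At time $t$, choose a chart in which the current point $z(t)$ has coordinates of modulus at most $3$. Refine the approximation by Newton's method. Compute the Taylor coefficients $a_0,\dots,a_M$ of the path to within $2^{-M}$, where $M=\mathrm{poly}$ is fixed below. They satisfy
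$$a_l=-D_zH_t^{-1}\,[w^l]\,H_{t+w}\Big(\sum_{i<l}a_iw^i\Big)\qquad(l\ge1).$$
Since $\|a_l\|_\infty\le4\rho_0^{-l}$ and $\|D_zH_t^{-1}\|\le A$, this recursion amplifies errors by at most $2^{\mathrm{poly}}$. So polynomial precision suffices.

Try each step length $h=\min(2^{-l},1-t)$ with $0\le l\le\lceil\log_2(4/\rho_0)\rceil$. Form $p(w)=\sum_{i\le M}\hat a_i(hw)^i$ from the computed coefficients, and test two conditions:

1. in each coordinate of $p$, the moduli of the coefficients sum to at most $R$;
2. in each coordinate of $H_{t+hw}(p(w))$, the moduli of the coefficients sum to at most $A^{-10}$.

In finite precision, we accept $h$ only if both conditions hold, and we always accept it if they hold with a factor of $2$ to spare. Take the largest accepted $h$.

*Accepted steps stay on the path.* Initially $\|p(0)-z(t)\|<A^{-3}$. As long as $\|p(w)-z(t+hw)\|\le A^{-3}$ for real $w\in[0,1]$, condition 1 keeps the path in the region covered by Lemma 9. Lemma 5 and condition 2 then improve this distance to
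$$2A\sqrt n\,A^{-10}\le A^{-8}.$$
By continuity, the improved bound holds up to $w=1$. Newton's method from $p(1)$ therefore converges quadratically to $z(t+h)$.

*Every tested $h\le\bar\rho(t)/4$ is accepted.* Each coordinate of $z$ is bounded by $R_0$ on the disc of radius $\bar\rho(t)/2$. If $\bar\rho=\rho_0$, this was shown in Section 5.2. Otherwise, each coordinate is holomorphic on the disc of radius $\rho$, and it is either constant or omits $0$ and $1$. Schottky's theorem then applies.

Thus $\|a_i\|_\infty h^i\le R_02^{-i}$, which gives condition 1. It also gives
$$\|p(w)-z(t+hw)\|_\infty\le(R_0+M+1)2^{-M}\qquad(|w|\le1).$$
The residual is a polynomial in $w$ of degree $O(MS)$. By Cauchy's estimate, condition 2 holds for a sufficiently large $M=\mathrm{poly}$.

Every step except the last therefore has $h\ge\bar\rho(t)/8$. Since $\bar\rho$ is $1$-Lipschitz, such a step contributes at least $1/9$ to the integral. ∎

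### 5.5 Completion of the proof

A zero at level $0$ corresponds to a choice of one factor from each $g_i$, with exactly $n_j$ factors in block $j$. Sample a weighted perfect matching by [JSV]. Then choose, for each $i$, a uniform factor of $g_i$ in its matched block, and solve the resulting linear system. This gives a level-$0$ zero within total variation distance $0.01$ of uniform. Follow it through the $n$ stages.

The stages are bijections, so an exactly uniform start gives a uniform path at every stage. By Lemmas 11 and 12, its expected total number of steps is $O(n^3\log A)$.

Stop the run after a sufficiently large polynomial time. By Markov's inequality and Lemmas 8 and 9, with probability at least $1/2$ it reaches an accurate approximation of a zero of $\tilde f$.

Divide each block by a coordinate of largest modulus. Then $\kappa|u_i(x)|<\varepsilon/2$, so $|f_i(x)|\le\varepsilon$ once the approximation is accurate enough. Check these inequalities exactly, and restart if the run failed. The output is always correct, and the expected number of runs is at most two. ∎
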